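\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\title{Doubly Exponentially Many Ideal Access Structures and Multilinear Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An access structure on $n$ participants is ideal if it has a perfect secret sharing scheme in which every share is as long as the secret. The classical ideal schemes come from matroids representable over fields, and they realize only $2^{O(n^3)}$ access structures.

A matroid is multilinear if it is represented by subspaces of equal dimension instead of vectors. Multilinear matroids over finite fields also give ideal schemes.

We show that the number of ideal access structures is doubly exponential in $n$. More precisely, we construct $2^{2^{n/4-o(n)}}$ matroids on $n+1$ elements that are multilinear over every field and define distinct access structures. It follows that almost all ideal access structures have no ideal multilinear scheme of dimension at most $2^{n/13}$. We also obtain a lower bound for ideal access structures whose minimal authorized sets have bounded size.
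\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ participants. An \textit{access structure} on $P$ is a family of subsets of $P$ that is closed under taking supersets. Its members are called \textit{authorized}. A \textit{perfect secret sharing scheme} for an access structure consists of jointly distributed random variables with finitely many values: a nonconstant secret and one share for each participant. The shares of every authorized set must determine the secret, and the shares of every other set must be independent of it. The scheme is \textit{ideal} if each share takes no more values than the secret, and an access structure is \textit{ideal} if it has an ideal scheme. We denote by $I(n)$ the number of ideal access structures on $n$ participants.

Shamir's threshold scheme~\cite{shamir} is ideal, and Brickell~\cite{brickell} extended it to all matroids representable over finite fields. Brickell and Davenport~\cite{bd} proved that every ideal access structure comes from a matroid, while Seymour~\cite{seymour} showed that some matroids give no ideal scheme. So the ideal access structures lie between those of representable matroids and those of all matroids.

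These two classes have very different sizes. There are $2^{2^{n-O(\log n)}}$ matroids on $n$ elements~\cite{knuth}, but by a theorem of Nelson~\cite{nelson} at most $2^{n^3/4}$ of them are representable over a field when $n\geq 12$. It is natural to ask on which side of this gap $I(n)$ lies. As far as we know, no lower bound on $I(n)$ exceeding $2^{\mathrm{poly}(n)}$ has been published.

Several results show that the ideal class is larger than the representable one. Simonis and Ashikhmin~\cite{sa} found that the non-Pappus matroid is multilinear and therefore gives an ideal scheme. Further examples were obtained in~\cite{pz} and, from fixed-point-free representations of groups, in~\cite{bbpt}. K\"uhne and Yashfe~\cite{ky} encoded finitely presented groups in matroids and proved that multilinearity is undecidable. Doubly exponential counts are known for two weaker properties. Nelson and van der Pol~\cite{np} obtained one for matroids satisfying Ingleton's inequality. Applebaum and Arkis~\cite{aa} realized doubly exponentially many access structures with shares that are a constant factor longer than the secret. Neither result produces ideal schemes.

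The purpose of this paper is to prove that $I(n)$ is doubly exponential:
$$n/4-o(n)\leq \log\log I(n)\leq n.$$
The upper bound is trivial, and we do not determine the exact constant.

Our matroids are built on a cycle whose edges carry group elements. This idea goes back to the gain graphs of Zaslavsky~\cite{zas}; its connection with group presentations is developed in~\cite{dfp} and~\cite{ky}. We replace each edge by a copy of Shamir's scheme, so that $m$ participants offer almost $2^m$ different group elements. Then we find a group in which an arbitrary matching between the paths in the two halves of the cycle is imposed. This step uses a counting argument of the kind known from Gromov's density model of random groups (see~\cite{ollivier}). The finite-dimensional representations that we need come from Wise's theorem on quasiconvex hierarchies~\cite{wise}.

\section{Definitions and preliminary results}

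All logarithms are binary. Let $K$ be a field, let $U$ be a finite-dimensional vector space over $K$, and let $N\geq 1$. Suppose that for each element $x$ of a finite set $E$ we have a linear map $\lambda_x:U\to K^N$. For $A\subseteq E$ put
$$U_A=\bigcap_{x\in A}\ker\lambda_x,\qquad r(A)=\frac{\dim U-\dim U_A}{N}.$$
The function $r$ is monotone and submodular, and it is at most 1 on singletons. So if all its values are integers, then it is the rank function of a matroid. Such a matroid is called \textit{multilinear over $K$}, and $N$ is the \textit{dimension} of the representation. The case $N=1$ is ordinary representability.

Let $E=P\cup\{x_0\}$ and $r(\{x_0\})=1$. The \textit{port} of the matroid at $x_0$ is the access structure
$$\{A\subseteq P \mid r(A\cup\{x_0\})=r(A)\}.$$
If $K$ is finite, choose $u\in U$ uniformly at random, take $\lambda_{x_0}(u)$ as the secret, and give $\lambda_x(u)$ to the participant $x$. A set $A$ from the port determines the secret. For any other set $A$ we have $r(A\cup\{x_0\})=r(A)+1$, so its shares are independent of the secret. We call this scheme an \textit{ideal multilinear scheme of dimension $N$}.

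We now turn to groups. A subgroup $H$ of a group $F$ is \textit{malnormal} if $H\cap gHg^{-1}$ is trivial for every $g\in F\setminus H$. We say that a group $\Gamma$ is \textit{admissible} if for every field $K$ and every finite set $\Phi\subseteq\Gamma\setminus\{1\}$ there is a representation $\rho:\Gamma\to GL_N(K)$, $N\geq1$, such that $\rho(w)-1$ is invertible for all $w\in\Phi$.

We use the following known results. The notions of word-hyperbolicity, quasiconvexity and virtual specialness are needed only to pass from one clause to the next.

\begin{theorem}\label{known}
\begin{enumerate}
\item {\rm (\cite{bf,kap})} Let $F$ and $F'$ be finitely generated free groups, and let $H$ be a finitely generated group embedded in each of them as a malnormal subgroup. Then the amalgamated product $F*_HF'$ is word-hyperbolic, and $H$ is quasiconvex in it.
\item {\rm (\cite{wise}, see also~\cite{agm})} If an amalgamated product of two finitely generated free groups is word-hyperbolic and the amalgamated subgroup is quasiconvex in it, then the product is virtually special.
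\item {\rm (\cite{hw,min})} Let $w$ be an element of infinite order in a virtually special word-hyperbolic group. Then there are a subgroup of finite index containing some positive power of $w$ and a homomorphism from this subgroup to $\mathbb Z$ that is nonzero on this power.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{adm}
A group $\Gamma=F*_HF'$ as in the first clause of Theorem~\ref{known} is admissible.
\end{lemma}

We also need a large set of words with few coincidences. Let $\Sigma$ be an alphabet of size $Q$, let $h\geq1$, and put
$$k=2h+5,\qquad \mu=h+3.$$
The \textit{left half} of a word $a\in\Sigma^k$ is $(a_1,\ldots,a_{\mu-1})$, and its \textit{right half} is $(a_{\mu+1},\ldots,a_k)$. For $W\subseteq\Sigma^k$ and $a\in W$, the entry of $a$ at position $j$ is \textit{private in $W$} if no other word of $W$ has the symbol $a_j$ at position $j$.

\begin{lemma}\label{words}
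If $Q\geq 8(4k+1)^k$, then there is a set $\mathcal A\subseteq\Sigma^k$ of at least $Q^h/2$ words with the following properties.
\begin{enumerate}
\item Distinct words of $\mathcal A$ have distinct left halves and distinct right halves.
\item For every $W\subseteq\mathcal A$ with $1\leq|W|\leq 4k+1$, the total number of entries private in $W$ is greater than $3|W|$.
\end{enumerate}
\end{lemma}

Lemmas~\ref{adm} and~\ref{words} are proved in the Appendix.

\section{Main results}

Our principal result is the following lower bound.

\begin{theorem}\label{main}
There is a constant $C$ such that for all sufficiently large $n$ there exist at least
$$2^{2^{\,n/4-C\sqrt{n\log n}}}$$
matroids on $n+1$ elements that are multilinear over every field and have distinct ports at a common element. In particular, $I(n)\geq 2^{2^{n/4-o(n)}}$.
\end{theorem}

Thus Nelson's bound has no analogue for multilinear matroids. Comparing the two bounds, we see that the familiar ideal schemes cover a vanishing part of all ideal access structures.

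\begin{cor}\label{almost}
Among the ideal access structures on $n$ participants, the proportion of those having an ideal multilinear scheme of dimension at most $2^{n/13}$ over some finite field tends to zero as $n\to\infty$. In particular, almost no ideal access structure is a port of a representable matroid.
\end{cor}

The same construction works when the minimal authorized sets are small.

\begin{theorem}\label{fixed}
For every $h\geq1$ there is $c>0$ such that, for all sufficiently large $n$, there are at least $2^{c\,n^h\log n}$ ideal access structures on $n$ participants whose minimal authorized sets have at most $4h+10$ members.
\end{theorem}

\section{Multilinear matroids from cycles of polynomials}\label{cycles}

Fix integers $q\geq2$ and $m\geq s\geq1$. The participants are the pairs $(j,i)$ with $1\leq j\leq q$ and $1\leq i\leq m$. The set $E$ consists of the participants and the element $x_0=(1,0)$. For $A\subseteq E$ put
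$$A_j=\{i\mid (j,i)\in A\},\qquad e(A_j)=\sum_{i\in A_j}2^i.$$
We call $A$ \textit{regular} if $|A_j|=s$ for all $j$. Given elements $g_1,\ldots,g_q$ of a group, we associate with a regular set $A$ the element
$$w(A)=g_1^{e(A_1)}g_2^{e(A_2)}\cdots g_q^{e(A_q)}.$$

\begin{prop}\label{matroid}
Let $g_1,\ldots,g_q$ be elements of infinite order in an admissible group $\Gamma$. Then there is a matroid on $E$ of rank at most $qs$ that is multilinear over every field and has the following property: a regular set $A$ of participants belongs to its port at $x_0$ if and only if $w(A)\neq1$.
\end{prop}

\begin{proof}
Let $K$ be a field. Let $\Phi$ consist of all nontrivial elements $w(A)$ with $A\subseteq E$ regular and of all elements $g_j^{2^i-2^{i'}}$ with $0\leq i'<i\leq m$. Choose $\rho:\Gamma\to GL_N(K)$ as in the definition of admissibility, and put
$$V=K^N,\qquad T_{j,i}=\rho(g_j)^{2^i}.$$
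For a fixed $j$ the operators $T_{j,i}$ are invertible and commute, and their pairwise differences are invertible.

Let $U$ be the space of $q$-tuples of polynomials
$$f_j(z)=p_{j,0}+p_{j,1}z+\dots+p_{j,s}z^s,\qquad p_{j,d}\in V,$$
satisfying $p_{j,s}=p_{j+1,0}$ for all $j$, where $j$ is read modulo $q$. The coefficients $p_{j,d}$ with $d<s$ are arbitrary, so $\dim U=qsN$. Define
$$\lambda_{(j,i)}(f_1,\ldots,f_q)=f_j(-T_{j,i})=\sum_{d=0}^s(-T_{j,i})^dp_{j,d}.$$
Each of these maps is onto $V$. We will show that $\dim U_A$ is a multiple of $N$ for every $A\subseteq E$.

First consider a single index $j$. The equality $f_j(-T_{j,i})=0$ means that $f_j=(z+T_{j,i})f$ for some polynomial $f$ with coefficients in $V$. In this case
$$f_j(-T_{j,i'})=(T_{j,i}-T_{j,i'})f(-T_{j,i'}),$$
and the first factor is invertible for $i'\neq i$. By induction, $f_j$ vanishes at $-T_{j,i}$ for all $i\in A_j$ if and only if
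$$f_j=\Bigl(\prod_{i\in A_j}(z+T_{j,i})\Bigr)R,\qquad \deg R\leq s-|A_j|,$$
and the polynomial $R$ is then unique. Put $z_j=p_{j,0}$, so that $p_{j,s}=z_{j+1}$. There are three possibilities.
\begin{itemize}
\item If $|A_j|>s$, then $f_j=0$. In particular $z_j=z_{j+1}=0$.
\item If $|A_j|=s$, then $R$ is the constant $z_{j+1}$. So $f_j$ is determined by $z_{j+1}$, and the only condition is $z_j=\rho(g_j^{e(A_j)})z_{j+1}$.
\item If $|A_j|<s$, then $z_j$ and $z_{j+1}$ are arbitrary. They determine the constant term of $R$ and its coefficient of degree $s-|A_j|$. The other $s-|A_j|-1$ coefficients of $R$ are free.
\end{itemize}
Therefore
$$\dim U_A=\dim Z_A+N\sum_{j:\,|A_j|<s}(s-|A_j|-1),$$
where $Z_A$ is the space of tuples $(z_1,\ldots,z_q)\in V^q$ satisfying the listed conditions.

Regard $z_1,\ldots,z_q$ as the vertices of a cycle in which the edge $j$ joins $z_j$ and $z_{j+1}$. Suppose that $A$ is not regular. Then the edges with $|A_j|=s$ split the vertices into paths, some of which may be single vertices. On each path the value at one vertex determines all the others. This value must be zero if the path contains an end of an edge with $|A_j|>s$, and otherwise it is free. So $\dim Z_A$ equals $N$ times the number of paths of the second kind.

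Suppose that $A$ is regular. Then $z_1$ determines the whole tuple, and the only condition is $z_1=\rho(w(A))z_1$. By the choice of $\rho$, we have $\dim U_A=N$ if $w(A)=1$ and $\dim U_A=0$ otherwise.

Thus the function $r$ is integer-valued and does not depend on $K$ or $\rho$. It defines a matroid of rank at most $qs$ that is multilinear over every field.

Finally, let $A$ be a regular set of participants. The set $A\cup\{x_0\}$ has $s+1$ elements with $j=1$ and $s$ elements for every other $j$. The argument for non-regular sets gives $U_{A\cup\{x_0\}}=0$. So $A$ belongs to the port exactly when $U_A=0$, that is, when $w(A)\neq1$.
\end{proof}

\section{Groups with a prescribed matching of words}

From now on $\Sigma$ is the family of all $s$-element subsets of $\{1,\ldots,m\}$, so $Q=\binom ms$. The map $e(\sigma)=\sum_{i\in\sigma}2^i$ is injective on $\Sigma$ and takes positive values. We assume that $Q\geq8(4k+1)^k$ and fix a set $\mathcal A\subseteq\Sigma^k$ given by Lemma~\ref{words}.

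Let $F$ be the free group on $x_1,\ldots,x_k$. For $a\in\mathcal A$ put
$$u_a=x_1^{e(a_1)}\cdots x_{\mu-1}^{e(a_{\mu-1})},\qquad v_a=x_{\mu+1}^{e(a_{\mu+1})}\cdots x_k^{e(a_k)},\qquad X_a=u_a\,x_\mu^{e(a_\mu)}\,v_a.$$
By the first property of $\mathcal A$, each of $u_a$ and $v_a$ determines $a$. Let $H$ be the subgroup of $F$ generated by the elements $X_a$.

\begin{lemma}\label{free}
The elements $X_a$, $a\in\mathcal A$, form a free basis of $H$.
\end{lemma}

\begin{proof}
Consider a nonempty product of factors $X_a^{\pm1}$ in which no factor is followed by its inverse. Each factor contains one power of $x_\mu$. Let $X_a^{\varepsilon}X_b^{\delta}$ be two consecutive factors. The element standing between their powers of $x_\mu$ will be called their \textit{link}. For $(\varepsilon,\delta)=(+,+),(+,-),(-,+),(-,-)$ it equals, respectively,
\begin{equation}\label{links}
v_au_b,\qquad v_av_b^{-1},\qquad u_a^{-1}u_b,\qquad u_a^{-1}v_b^{-1}.
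\end{equation}
In the second and third cases $a\neq b$. So every link is nontrivial and does not involve $x_\mu$. Hence no letter $x_\mu$ cancels, and the product is nontrivial.
\end{proof}

\begin{lemma}\label{mal}
The subgroup $H$ is malnormal in $F$.
\end{lemma}

\begin{proof}
Assume that $p=gp'g^{-1}$ for some nontrivial $p,p'\in H$ and some $g\notin H$. Replacing $g$ by another element of $HgH$, we may suppose that $p$ and $p'$ are cyclically reduced with respect to the basis of $H$. Repeating their expressions in both directions, we obtain two periodic reduced sequences of factors
$$\bigl(X_{a^i}^{\varepsilon_i}\bigr)_{i\in\mathbb Z}\quad\mbox{and}\quad\bigl(X_{b^i}^{\delta_i}\bigr)_{i\in\mathbb Z}.$$

Read the first sequence as a path in the Cayley tree of $F$ and freely reduce its links. By the proof of Lemma~\ref{free}, the result is a line. The element $p$ translates this line, so it is the axis of $p$. The maximal segments of the axis labelled by powers of $x_\mu$ correspond to the factors, and consecutive segments are joined by the links~\eqref{links}. When the $i$-th segment is read in the positive direction of $x_\mu$, it has length $e(a^i_\mu)$ and starts at a vertex $\eta_iu_{a^i}$ with $\eta_i\in H$. The axis of $p'$ has the same description, with some elements $\eta_i'\in H$.

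The element $g$ maps the axis of $p'$ onto the axis of $p$ and preserves labels and direction. So after a shift of indices the two sequences have the same links, and for all $i$
$$\varepsilon_i=\delta_i,\qquad a^i_\mu=b^i_\mu,\qquad \eta_iu_{a^i}=g\eta'_iu_{b^i}.$$
If $a^i=b^i$ for some $i$, the last equality gives $g\in H$. Hence $a^i\neq b^i$ for all $i$.

Suppose that $\varepsilon_i=\varepsilon_{i+1}=+$. Then $v_{a^i}u_{a^{i+1}}=v_{b^i}u_{b^{i+1}}$. Both sides are positive words, so $v_{a^i}=v_{b^i}$ and $a^i=b^i$, which is impossible. Two consecutive minus signs are excluded in the same way. Thus the signs alternate. It follows that for each $i$ the two neighbouring indices can be named $j$ and $j'$ so that
\begin{equation}\label{turn}
u_{a^i}^{-1}u_{a^j}=u_{b^i}^{-1}u_{b^j},\qquad v_{a^i}v_{a^{j'}}^{-1}=v_{b^i}v_{b^{j'}}^{-1}.
\end{equation}
Since the sequences are reduced, $a^i$ differs from $a^j$ and $a^{j'}$, and $b^i$ differs from $b^j$ and $b^{j'}$.

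Let $d$ be the first position where $a^i$ and $a^j$ differ. Then $d<\mu$, and the reduced form of $u_{a^i}^{-1}u_{a^j}$ is
$$x_{\mu-1}^{-e(a^i_{\mu-1})}\cdots x_{d+1}^{-e(a^i_{d+1})}\;x_d^{\,e(a^j_d)-e(a^i_d)}\;x_{d+1}^{e(a^j_{d+1})}\cdots x_{\mu-1}^{e(a^j_{\mu-1})}.$$
This word determines $d$ and the symbols $a^i_{d+1},\ldots,a^i_{\mu-1}$. By~\eqref{turn}, the word $a^i$ therefore agrees with $b^i$ at the positions $d+1,\ldots,\mu-1$. It agrees with $a^j$ at the positions before $d$. Similarly, at all but one of the positions of its right half, $a^i$ agrees with $b^i$ or with $a^{j'}$. Also $a^i_\mu=b^i_\mu$.

We conclude that $a^i$ has at most two private entries in any set containing $a^{i-1},a^i,a^{i+1}$ and $b^i$. The symmetric statement holds for $b^i$.

Let $W$ be the set of all words $a^i$ and $b^i$. At most $2|W|$ entries are private in $W$, so the second property of $\mathcal A$ implies $|W|>4k+1$. Consider the sets
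$$W_t=\{a^i,b^i\mid 0\leq i\leq t\}.$$
They start with two words, grow by at most two words at each step, and exhaust $W$ by periodicity. Hence $|W_t|\in\{4k,4k+1\}$ for some $t$. Apart from $a^0,b^0,a^t,b^t$, every word of $W_t$ has at most two entries private in $W_t$. So the total number of private entries is at most $2|W_t|+4k\leq3|W_t|$. This contradicts the second property of $\mathcal A$.
\end{proof}

Let $F'$ be the free group on $y_1,\ldots,y_k$, and let $Y_a\in F'$ be obtained from $X_a$ by replacing each $x_j$ with $y_j$.

\begin{prop}\label{group}
For every permutation $\pi$ of $\mathcal A$ the group
$$\Gamma_\pi=\bigl\langle x_1,\ldots,x_k,y_1,\ldots,y_k \bigm| X_a=Y_{\pi(a)},\ a\in\mathcal A\bigr\rangle$$
is admissible, and its generators have infinite order. For $a,b\in\mathcal A$, the equality $X_a=Y_b$ holds in $\Gamma_\pi$ if and only if $b=\pi(a)$.
\end{prop}

\begin{proof}
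By Lemma~\ref{free}, the map $X_a\mapsto Y_{\pi(a)}$ extends to an isomorphism between $H$ and its copy in $F'$. So $\Gamma_\pi$ is an amalgamated product $F*_HF'$. It is admissible by Lemmas~\ref{adm} and~\ref{mal}.

Both $F$ and $F'$ embed in the amalgamated product. Hence the generators have infinite order and the elements $Y_b$ remain distinct. The last assertion follows.
\end{proof}

\section{The number of ideal access structures}

Combining the two previous sections, we obtain a bound that contains Theorems~\ref{main} and~\ref{fixed}.

\begin{theorem}\label{general}
Let $h\geq1$, $k=2h+5$, $Q=\binom ms\geq8(4k+1)^k$, and $n\geq2km$. Then there are at least $\lceil Q^h/2\rceil!$ matroids of rank at most $2ks$ on $n+1$ elements that are multilinear over every field and have distinct ports at a common element.
\end{theorem}

\begin{proof}
First let $n=2km$. For each permutation $\pi$ of $\mathcal A$, apply Proposition~\ref{matroid} to the group $\Gamma_\pi$ with $q=2k$ and
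$$(g_1,\ldots,g_{2k})=(x_1,\ldots,x_k,\,y_k^{-1},\ldots,y_1^{-1}).$$
For $a,b\in\mathcal A$, let $A(a,b)$ be the regular set of participants whose parts $A_1,\ldots,A_{2k}$ are $a_1,\ldots,a_k,b_k,\ldots,b_1$. Then $w(A(a,b))=X_aY_b^{-1}$.

By Propositions~\ref{matroid} and~\ref{group}, the set $A(a,b)$ is unauthorized if and only if $b=\pi(a)$. So the port determines $\pi$, and we obtain $|\mathcal A|!$ distinct ports.

If $n>2km$, give each additional participant a copy of the map $\lambda_{(1,1)}$. This changes neither the rank nor the status of the sets $A(a,b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put
$$h=\Bigl\lfloor\tfrac14\sqrt{n/\log n}\Bigr\rfloor,\qquad m=\lfloor n/(2k)\rfloor,\qquad s=\lfloor m/2\rfloor.$$
Then $m=(1+o(1))\sqrt{n\log n}$ and $Q\geq2^m/(m+1)$. On the other hand,
$$\log\bigl(8(4k+1)^k\bigr)=\bigl(\tfrac14+o(1)\bigr)\sqrt{n\log n}.$$
So Theorem~\ref{general} applies for large $n$. Since $h=(k-5)/2$, we have
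$$\log Q^h\geq hm-h\log(m+1)\geq\frac n4-\frac{5n}{4k}-h-h\log(m+1)=\frac n4-O\bigl(\sqrt{n\log n}\bigr).$$
It remains to use $M!\geq2^M$ for $M\geq4$. The ports are ideal because the matroids are multilinear over finite fields.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fixed}]
Apply Theorem~\ref{general} with $s=1$ and $Q=m=\lfloor n/(2k)\rfloor$. A minimal member of a port is independent in the matroid, so it has at most $2k=4h+10$ elements.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{almost}]
Take an ideal multilinear scheme of dimension $N$ and replace each map $\lambda_x$ by its $N$ coordinate functionals. We obtain a representable matroid on $(n+1)N$ labelled elements, and this matroid determines the access structure. By Nelson's theorem~\cite{nelson}, for $n\geq 11$ there are at most $2^{(n+1)^3N^3/4}$ such matroids. The sum of these numbers over $N\leq2^{n/13}$ is at most $2^{2^{3n/13+O(\log n)}}$. Since $3/13<1/4$, the claim follows from Theorem~\ref{main}.
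\end{proof}

We end with a limitation of the method. For even $q$ and $n=qm$, a matroid from Proposition~\ref{matroid} is determined by $q$, $m$, $s$ and the family of regular sets with $w(A)=1$. The equality $w(A)=1$ says that the product of the first $q/2$ factors is equal to the inverse of the product of the others. Each of these two products has at most $2^{n/2+1}$ possible expressions, so the family is determined by a partition of a set of size at most $2^{n/2+2}$. Hence no choice of groups in Section~\ref{cycles} gives more than $2^{2^{n/2+o(n)}}$ matroids of this form. Whether $\log\log I(n)=n-o(n)$ remains open.

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{adm}]
Let $K$ be a field and let $\Phi\subseteq\Gamma\setminus\{1\}$ be finite. An amalgamated product of torsion-free groups is torsion-free, so all elements of $\Phi$ have infinite order. By the three clauses of Theorem~\ref{known}, for each $w\in\Phi$ there are a subgroup $\Gamma_w$ of finite index and a homomorphism $\varphi_w:\Gamma_w\to\mathbb Z$ that is nonzero on some positive power of $w$. Then $\varphi_w$ is nonzero on every positive power of $w$ lying in $\Gamma_w$.

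Choose a normal subgroup $\Lambda$ of finite index $d$ in $\Gamma$ that is contained in all $\Gamma_w$. Let $\gamma_1,\ldots,\gamma_d$ be representatives of its cosets, and put
$$\Psi=\{\gamma_i^{-1}w^d\gamma_i\mid w\in\Phi,\ 1\leq i\leq d\}\subseteq\Lambda.$$
The homomorphism $x\mapsto\varphi_w(\gamma_ix\gamma_i^{-1})$ from $\Lambda$ to $\mathbb Z$ is nonzero on $\gamma_i^{-1}w^d\gamma_i$. List all these homomorphisms as $\psi_1,\ldots,\psi_l$. For each $x\in\Psi$, the sum $\sum_jt^j\psi_j(x)$ is a nonzero polynomial in $t$. So for a suitable integer $t$ the homomorphism $\varphi=\sum_jt^j\psi_j$ is nonzero on every element of $\Psi$.

The algebraic closure of $K$ is infinite, so it contains an element $\zeta\neq0$ such that $\zeta^{\varphi(x)}\neq1$ for all $x\in\Psi$. Let $\rho$ be the $d$-dimensional representation of $\Gamma$ over $K(\zeta)$ induced from the character $x\mapsto\zeta^{\varphi(x)}$ of $\Lambda$. For $w\in\Phi$ the matrix $\rho(w^d)$ is diagonal with entries $\zeta^{\varphi(\gamma_i^{-1}w^d\gamma_i)}$, and none of them equals 1. Hence $\rho(w)^d-1$ is invertible, and so is its factor $\rho(w)-1$. Since $K(\zeta)$ is a finite extension of $K$, we may regard $\rho$ as a finite-dimensional representation over $K$.
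\end{proof}

\begin{proof}[Proof of Lemma~\ref{words}]
Choose $Q^h$ words from $\Sigma^k$ independently and uniformly at random. For a set $J$ of $t$ indices, let $t_j$ be the number of distinct symbols at position $j$ in the words with these indices, and put
$$c(J)=\sum_{j=1}^k(t-t_j).$$

At each position, equality of symbols defines a partition of $J$. There are at most $t^{kt}$ ways to choose these $k$ partitions. If they have $t_1,\ldots,t_k$ classes, then the probability that the symbols are constant on all classes is $Q^{-\sum_j(t-t_j)}$. So the expected number of sets $J$ with $1\leq |J|\leq4k+1$ and $c(J)\geq(h+1)|J|$ is at most
$$\sum_{t=1}^{4k+1}Q^{ht}\,t^{kt}\,Q^{-(h+1)t}\leq\sum_{t\geq1}8^{-t}=\frac17.$$

Each half of a word has length $h+2$. So the expected number of pairs of indices whose words have equal left halves or equal right halves is at most $Q^{2h}Q^{-h-2}=Q^{h-2}$. By Markov's inequality, there are more than $Q^h/2$ such pairs with probability at most $2/Q^2$.

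Since $1/7+2/Q^2<1$, there is an outcome with no set $J$ of the above kind and with at most $Q^h/2$ such pairs. Delete one word from each pair, and let $\mathcal A$ be the set of remaining words. It has at least $Q^h/2$ elements and satisfies the first property.

Let $W\subseteq\mathcal A$ have $t$ words, $1\leq t\leq4k+1$, and let $J$ be the set of their indices. A symbol occurring $l\geq2$ times at some position gives $l$ non-private entries and contributes $l-1\geq l/2$ to $c(J)$. So there are at most $2c(J)<2(h+1)t$ non-private entries. Hence the number of private entries is greater than $(k-2h-2)t=3t$.
\end{proof}

\end{document}
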